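\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}

\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pj}{\mathbb P}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Rc}{\mathcal R}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title{Non-zero coefficients mod $\ell$ of modular forms with a pole}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a weakly holomorphic modular form of half-integral or integral weight which keeps a pole modulo a prime $\ell$ has $\gg X^{2/3}/(\log X)^2$ coefficients of index at most $X$ that are non-zero modulo $\ell$. For such forms this gains a power of $X$ over the bound $\sqrt X/\log\log X$ of Bella\"{\i}che, Green and Soundararajan. In particular, $p(n)$ is prime to $3$ for $\gg X^{2/3}/(\log X)^2$ integers $n\le X$.
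\end{abstract}

\maketitle

\section{Introduction}

\noindent Fix a prime $\ell$, the ring of integers $\Oc$ of a number field, and a prime $\lambda$ of $\Oc$ dividing $\ell$. Extend $\lambda$ to a place of $\overline\Q\subset\mathbb C$. Let $f=\sum a_nq^n$ be a weakly holomorphic modular form of weight $k\in\frac12\Z$ on $\Gamma_1(N)$, with all $a_n\in\Oc$. After enlarging $N$ we may suppose that $12\ell\mid N$, and we write $N=N_0\ell^h$ with $\ell\nmid N_0$.

For $\gamma\in\Gamma_0(\ell^h)$ the expansion of $f|\gamma$ is integral at our place (Lemma~\ref{prelim}). We say that $f$ \emph{has a pole mod $\lambda$} if the reduction of one of these expansions contains a negative power of $q$. This holds, for instance, if $a_n\not\equiv0\pmod\lambda$ for some $n<0$.

\begin{theorem}\label{main}
If $f$ has a pole mod $\lambda$, then
$$\#\{n\le X:\ a_n\not\equiv0\pmod\lambda\}\gg\frac{X^{2/3}}{(\log X)^2},$$
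and the same bound holds with $n$ restricted to any fixed residue class to a modulus prime to $N$. If we assume only that $f\pmod\lambda$ is not constant, then
$$\#\{n\le X:\ a_n\not\equiv0\pmod\lambda\}\gg\sqrt X.$$
\end{theorem}

In half-integral weight, Bella\"{\i}che, Green and Soundararajan \cite[Theorem 1]{BGS} proved the lower bound $\sqrt X/\log\log X$. The first assertion is our main result. The second, which they suggested and which is best possible in general, is a by-product of the proof. We give three applications.

\begin{example}
The form $\eta(24z)^{-1}=\sum p(n)q^{24n-1}$ has a pole modulo every prime. Hence, for every $\ell$,
\begin{equation}\label{part}
\#\{n\le X:\ \ell\nmid p(n)\}\gg\frac{X^{2/3}}{(\log X)^2},
\end{equation}
and this persists in every progression whose modulus is prime to $6\ell$. For odd $\ell$ the best bound we know of in the literature is that of \cite{BGS}. The case $\ell=3$ is of special interest. There the exponents $24n-1$ all lie in the class of the pole modulo $3$, so the pole cannot be removed by discarding classes modulo $\ell$, as is often done for $\ell\ge5$.

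For $\ell=2$ more than \eqref{part} is known. Zheng \cite[Appendix]{OS} obtained $\gg\sqrt X$. Wang then reached the exponent $3/4$ in \cite{W1}, and the bound $X^{4/5}/\log X$ in \cite{W2}. Wang's arguments use the Hecke operators $T_p$ of integral weight, which act on $\eta(24z)^{-1}$ modulo $2$ but not modulo odd primes.
\end{example}

\begin{example}
The traces of singular moduli are, up to sign, the coefficients of Zagier's form $q^{-1}-2+248q^3-\cdots$ of weight $3/2$ (see \cite{Z}). So for every $\ell$ there are $\gg X^{2/3}/(\log X)^2$ discriminants $-X\le -d<0$ whose trace is prime to $\ell$.
\end{example}

\begin{example}
Theorem~\ref{main} applies to the $j$-invariant modulo every prime. This includes the primes $3\le\ell\le11$, which were left open in \cite[Example 3]{BGS}.
\end{example}

Like the work of Ono and Skinner \cite{OSk} and of Bruinier and Ono \cite{BO}, our proof looks for non-zero coefficients whose index has a prescribed large divisor. We take this divisor to be a product of two primes, and we find many coefficients for each product.

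\begin{theorem}\label{pair}
Suppose that $f$ has a pole mod $\lambda$. There is a constant $C_0$ such that, for all large $R$ and all distinct primes $p,p'\in[R,2R]$ congruent to $1$ modulo $N$,
$$\#\{1\le n\le C_0R^4:\ a_{pp'n}\not\equiv0\pmod\lambda\}\gg R^2.$$
\end{theorem}

To prove this we arrange the translates of $\sum a_{pp'n}q^{n/pp'}$ under the modular group in a matrix indexed by $\Pj^1(\F_p)\times\Pj^1(\F_{p'})$. Each term of the series contributes a matrix of rank one. So if few coefficients are non-zero, the large minors vanish to high order at many cusps. On the other hand, the pole of $f$ gives each entry its own cusps, at which it dominates all the other entries. This forces the matrix to have large rank, so some large minor is not identically zero. Counting the zeros and poles of that minor gives the theorem.

The poles would overwhelm this count if they occurred at every cusp. To make them rare we first restrict the exponents to one class modulo a power of $\ell$. Here we are close to Wang \cite[Lemma 2.2]{W2}. For polynomials in $\eta(24z)^{-1}$ over $\F_2$, Wang showed that such subseries are Galois conjugate, bounded their orders by taking a norm, and exploited the fact that polar terms occupy few classes. Lemma~\ref{sections} below is a version of this for all primes and levels, proved with Igusa curves. Isolating one dominant translate at a well-chosen cusp is a device used by Radu \cite{Ra}. The matrix and the bound for its rank appear to be new.

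We do not expect the exponent $2/3$ to be sharp. The expectation recorded in \cite{BGS} is that a positive proportion of the coefficients are non-zero, and we fall well short of this. Section~\ref{opt} explains where the method stops.

\section{Deduction of Theorem~\ref{main} from Theorem~\ref{pair}}

\subsection{Preliminary lemmas}

A bar denotes reduction at our place, and $\F=\overline{\F}_\ell$ is the residue field. Reduced series lie in $\Omega=\bigcup_{\ell\nmid m}\F((q^{1/m}))$. Their exponents are $\ell$-integral, so they have residue classes modulo any power of $\ell$. We write $\ord$ for the least exponent of a series, and $O(q^Y)$ for a series of order at least $Y$. Implied constants, and constants called $C$, depend only on $f$ and the place. We put $e(x)=\exp(2\pi\sqrt{-1}\,x)$. For $\gamma=\mat abcd$ we put $a(\gamma)=a$ and $(f|\gamma)(z)=(cz+d)^{-k}f(\gamma z)$, with the principal branch.

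Let $M\ge3$ be prime to $\ell$, let $T>2$ be a power of $\ell$, and put $\Gamma=\Gamma(M)\cap\Gamma_1(T)$. Let $\Rc=\Rc(M,T)$ be the ring of weakly holomorphic modular functions for $\Gamma$ whose coefficients lie in a number field and are integral at our place. We use the following standard facts; see \cite{I}, \cite[Chapter II]{K} and \cite[Chapter 12, especially \S12.9]{KM}.

\begin{itemize}
\item[(I1)] The ring $\Rc$ and the kernel of reduction are stable under $\phi\mapsto\phi\circ\gamma$ for $\gamma\in\Gamma_0(T)$. We write $F\mapsto F^\gamma$ for the induced action on the fraction field $\Lc\subset\Omega$ of $\overline\Rc$.
\item[(I2)] The field $\Lc$ is the function field of the Igusa curve of level $T$ over $X(M)_\F$. It is Galois over $\F(j)$ with group $\Gamma_0(T)/\pm\Gamma$. Elements of $\overline\Rc$ have poles only at cusps and supersingular points.
\item[(I3)] If $\delta=[\Lc:\F(j)]$ and $g$ is the genus of $\Lc$, then $2g-2+\#\{\text{cusps}\}=T\delta/12$.
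\end{itemize}

The symbol $\E$ and the word ``probability'' refer to a uniformly chosen $\gamma$ in
\begin{equation}\label{group}
\Gamma_0(T)/\Gamma\cong\SL_2(\Z/M\Z)\times(\Z/T\Z)^\times,\qquad \gamma\mapsto(\gamma\bmod M,\ a(\gamma)\bmod T).
\end{equation}

Let $E$ be the normalized Eisenstein series of level one and weight $4(\ell-1)$. It is congruent to $1$ modulo $\ell$, and it lifts the fourth power of the Hasse invariant. Thus
$$W=\overline{E^3/\Delta^{\ell-1}}=\overline\Delta^{\,1-\ell}$$
is a polynomial in $j$ of degree $\ell-1$ which vanishes at every supersingular $j$-invariant. Let $\Ac$ be the integral closure of $\F[j]$ in $\Omega$.

The series $\theta=\sum_{n\in\Z}q^{n^2}$ has no zeros in the upper half plane. If $\ell$ is odd, each $\theta|\gamma$ is an integral series in $q^{1/4}$, of order $0$ or $1/4$, whose leading coefficient is a unit. If $\ell=2$, then $\overline\theta=1$, and $\theta|\gamma$ is a root of unity times $\theta$ for all $\gamma\in\Gamma_0(\ell^h)\subset\Gamma_0(4)$.

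\begin{lemma}\label{prelim}
Let $\gamma\in\Gamma_0(\ell^h)$.

{\rm(a)} The form $f|\gamma$ has an integral expansion in $q^{1/N_0}$. Up to a non-zero constant factor, its reduction $f_\gamma$ depends only on the coset $\Gamma_1(N)\gamma$.

{\rm(b)} Let $\alpha$ be an upper triangular integer matrix with positive diagonal entries and determinant prime to $\ell$. Write $\alpha\gamma=\gamma'\beta$, where $\gamma'\in\SL_2(\Z)$, $\beta=\mat AB0{A'}$, and $A>0$ is the greatest common divisor of the first column of $\alpha\gamma$. Then $\gamma'\in\Gamma_0(\ell^h)$, and $(f\circ\alpha)|\gamma$ reduces to a non-zero multiple of $f_{\gamma'}(\beta z)$. Here $z\mapsto\beta z$ stands for the substitution $q^\mu\mapsto\overline{e(\mu B/A')}\,q^{\mu A/A'}$.

{\rm(c)} There is an integer $C$, independent of $\gamma'$ and $\beta$, such that $W^Cf_{\gamma'}(\beta z)$ and $W^C\overline\theta^{\,-1}$ lie in $\Ac$.
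\end{lemma}

\begin{proof}
For (a), apply (I1) to $f/\theta^{2k}\in\Rc(N_0,\ell^h)$.

For (b), let $\alpha_{22}$ be the lower right entry of $\alpha$. The lower left entry of $\gamma'$ is $\alpha_{22}/A$ times that of $\gamma$. Moreover $(f\circ\alpha)|\gamma=(\alpha_{22}/A')^k(f|\gamma')(\beta z)$. Since $\alpha_{22}$, $A$ and $A'$ are prime to $\ell$, both claims follow.

For (c), apply (I1) and (I2) to $f^{24}/\Delta^{2k}$ to get $f_{\gamma'}^{24}/\overline\Delta^{\,2k}\in\Ac[1/W]$. The ring $\Ac[1/W]$ is integrally closed in $\Omega$, so it contains $\overline\Delta^{\,\pm1}$, and then $f_{\gamma'}$. By (a), a single $C$ makes $W^Cf_{\gamma'}\in\Ac$ for all $\gamma'$. The same argument applies to $1/\theta$.

Now $j(\beta z)$ and $\Delta(\beta z)/\Delta(z)$ are integral over $\Z[1/\det\beta][j]$, by \cite[Ch.~5, \S2 and Ch.~12, \S2]{L}. So $z\mapsto\beta z$ maps $\Ac$ into $\Ac$, and $W/W(\beta z)\in\Ac$. Therefore
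$$W^Cf_{\gamma'}(\beta z)=\big(W/W(\beta z)\big)^C\cdot(W^Cf_{\gamma'})(\beta z)\in\Ac.\qedhere$$
\end{proof}

From now on $t$ is a large power of $\ell$, and $T=\ell t$. The constants in the next lemma depend only on $\ell$. In particular they do not depend on $M$.

\begin{lemma}\label{sections}
For each $\rho\in\Z/t\Z$ there is an $\F$-linear map $\pi:\Lc\to\Lc$ with the following properties.

{\rm(a)} For $F\in\Lc$ and $\gamma\in\Gamma_0(T)$, the series $(\pi F)^\gamma$ consists of the terms of $F^\gamma$ whose exponent is $\equiv\rho\,a(\gamma)^2\pmod t$.

{\rm(b)} Let $F_1,F_2,\ldots\in\overline\Rc$, and let $u\ge0$ be such that $W^uF_i\in\Ac$ for all $i$. If $D\in\Lc$ is non-zero and is a homogeneous polynomial of degree $r$ over $\F$ in the $\pi F_i$, then
$$\E\,\ord D^\gamma\ll r(t^2+u).$$
\end{lemma}

\begin{proof}
For $0<a<T$ prime to $\ell$, put
$$\Xi_a=q^{6a^2-6aT+T^2}\prod_{n\ge0}(1-q^{Tn+a})^{12T}(1-q^{Tn+T-a})^{12T}.$$
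This is the $12T$-th power of the Siegel function of index $(a/T,0)$, evaluated at $Tz$. By \cite[Ch.~2, \S1]{KL}, $\Xi_1$ is a modular unit, and $\Xi_1\circ\gamma=\Xi_a$ whenever $\gamma\in\Gamma_0(T)$ and $a(\gamma)\equiv a\pmod T$. So $\Xi_1$ is a unit of $\Rc$, and $\overline\Xi_1^{\,\gamma}\in q^{6a^2}\F_\ell((q^T))$.

If $\ell\ge5$, put $H=\overline\Xi_1$ and $w=6$. If $\ell\le3$, then $q\,d/dq$ kills $\overline\Xi_1$. This derivation does not kill $j$, so its kernel on $\Lc$ is the subfield $\Lc^\ell$ of $\ell$-th powers. We may thus write $\overline\Xi_1=H^\ell$ with $H\in\Lc$, and we put $w=6/\ell$. In both cases $\ell\nmid w$, the zeros and poles of $H$ are cusps or supersingular points, and
$$H^\gamma\in q^{w\,a(\gamma)^2}\F_\ell((q^t)).$$
In particular $H\notin\Lc^\ell$, so $\Lc=\bigoplus_{0\le i<t}H^i\Lc^t$. Let $\pi$ be the projection onto the summand with $iw\equiv\rho\pmod t$. The exponents of a $t$-th power are $\equiv0\pmod t$, and (a) follows.

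For (b), put $\omega=dH/H$. For each normalized valuation $v$ of $\Lc/\F$, put $m_v=v(\omega)+1\ge0$. We claim that if $s$ is a power of $\ell$ and $F'$ is the component of $F$ in one of the spaces $H^i\Lc^s$, then
\begin{equation}\label{loss}
v(F')\ge v(F)-(s-1)m_v.
\end{equation}
The derivation $\partial F=dF/\omega$ satisfies $v(\partial F)\ge v(F)-m_v$, and it acts on $H^i\Lc^\ell$ as multiplication by $i$. The projection onto this space is therefore $1-(\partial-i)^{\ell-1}$, which proves \eqref{loss} for $s=\ell$.

In general write $i=i_0+\ell i_1$ with $0\le i_0<\ell$. Let $H^{i_0}G^\ell$ be the component of $F$ in $H^{i_0}\Lc^\ell$. Then $F'=H^{i_0}(G')^\ell$, where $G'$ is the component of $G$ in $H^{i_1}\Lc^{s/\ell}$. By induction the total loss is at most $(\ell-1)m_v+\ell(s/\ell-1)m_v=(s-1)m_v$, as claimed.

Let $S$ consist of the cusps, the supersingular points and the zeros of $\omega$. At a place outside $S$, the function $H$ is a unit and $\partial$ preserves the local ring. The same induction then shows that $\pi$ preserves the local ring. There are $O(\delta)$ cusps and supersingular points, and $\omega$ has at most simple poles, all at such points. Hence, by (I3), $|S|\ll T\delta$ and
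$$\sum_{v\in S}m_v=2g-2+|S|\ll T\delta.$$

At a place $v$ which is not a cusp, $v(F_i)\ge-u\,v(W)$. The sum of $v(W)$ over these places is $(\ell-1)\delta$. Since the divisor of $D$ has degree zero,
$$\sum_{v\text{ cusp}}v(D)=-\sum_{v\text{ not a cusp}}v(D)\le r\Big(u(\ell-1)\delta+t\sum_{v\in S}m_v\Big)\ll r(u+t^2)\delta.$$
The left side is the order in $q$ of the norm of $D$ to $\F(j)$, and this order equals $\delta\,\E\ord D^\gamma$.
\end{proof}

To apply Lemma~\ref{sections} we need to pass to weight zero without disturbing the classes of the exponents modulo $t$. Choose an integer $s\in[|k|,|k|+t+1]$ and put $s'=2k+8(\ell-1)s\ge0$. If $\ell$ is odd, choose $s$ so that $t\mid s'$. The form
$$\psi=E^s\theta^{-s'}$$
is weakly holomorphic of weight $-k$ on $\Gamma_1(4)$. For $\gamma\in\Gamma_0(\ell^h)$, the reduction $\psi_\gamma$ of $\psi|\gamma$ is a constant multiple of $(\overline{\theta|\gamma})^{-s'}$. Hence
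\begin{equation}\label{psi}
\text{the exponents of $\psi_\gamma$ are $\equiv0\pmod t$},\qquad -Ct\le\ord\psi_\gamma\le0,\qquad W^{Ct}\overline\psi\in\Ac.
\end{equation}

We shall also use repeatedly the following remark. If $\nu\ne0$ is a fixed $\ell$-integral rational number, then
\begin{equation}\label{fibres}
\text{the map $(\Z/T\Z)^\times\to\Z/t\Z$, $a\mapsto\nu a^2$, has fibres of size $O_\nu(1)$.}
\end{equation}

\subsection{Non-constant forms}

Choose $n_1\neq0$ with $\overline a_{n_1}\ne0$. Take $M=N_0$, $\rho=n_1$ and $F=\overline{f\psi}$. Then $\pi F\neq0$, and $\ord(\pi F)^\gamma\ge-Ct$ for every $\gamma$. By Lemma~\ref{prelim}(c), \eqref{psi} and Lemma~\ref{sections}(b),
$$\E\max(\ord(\pi F)^\gamma,0)\ll t^2.$$
With probability $\gg1$ we have $\gamma\in\Gamma_1(N)$. In that case $a=a(\gamma)$ is uniform among the classes modulo $T$ that are $1$ modulo $\ell^h$, and
$$(\pi F)^\gamma=\overline\psi\sum_{n\equiv n_1a^2\ (t)}\overline a_nq^n.$$
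So for at least half of these $a$ there is an $n\le Ct^2$ with $n\equiv n_1a^2\pmod t$ and $\overline a_n\ne0$. By \eqref{fibres} this gives $\gg t$ distinct values of $n$. Taking $t\asymp\sqrt X$ proves the last assertion of Theorem~\ref{main}.

\subsection{Forms with a pole}

Put $R=(X/4C_0)^{1/6}$. There are $\gg R^2/(\log R)^2$ pairs $\{p,p'\}$ as in Theorem~\ref{pair}, and each gives $\gg R^2$ positive integers $pp'n\le X$ with non-zero coefficient. For large $X$, a positive integer up to $X$ has at most six prime factors of size at least $R$, so it arises from at most $15$ pairs. We obtain $\gg R^4/(\log R)^2$ distinct integers, which is the first bound of Theorem~\ref{main}.

Now let $m$ be prime to $N$. The series
$$\sum_{n\equiv b\ (m)}a_nq^n=\frac1m\sum_{i=-1}^{m-2}e(-bi/m)f(\alpha_iz),\qquad \alpha_i=\mat mi0m,$$
is a weakly holomorphic form on $\Gamma_1(Nm^2)$. It suffices to show that it has a pole mod $\lambda$. Choose $\gamma_0\in\Gamma_0(\ell^h)$ for which $-\nu=\ord f_{\gamma_0}<0$ is least. Choose $\gamma\in\SL_2(\Z)$ congruent to $\gamma_0\diag(m,m^{-1})$ modulo $N$ and to $\mat10m1$ modulo $m^2$.

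Apply Lemma~\ref{prelim}(b) to $\alpha_i\gamma$. We find $A=m\gcd(1+i,m)$, so that $A/A'=\gcd(1+i,m)^2$. For $i=-1$ we may take $\beta=\diag(m^2,1)$, and then $\gamma'\in\Gamma_1(N)\gamma_0$. This term has order $-\nu m^2$, and every other term has larger order. So the pole survives, as required.

\section{Proof of Theorem~\ref{pair}}

\noindent Put $Q=pp'$ and $M=N_0Q$, and let $t$ be the power of $\ell$ in $[R,\ell R)$. Consider
$$G(z)=\sum_na_{Qn}q^{n/Q}=\frac1Q\sum_{i=0}^{Q-1}f(\alpha_iz),\qquad\alpha_i=\mat1{iQ}0{Q^2}.$$
The forms $G(Qz)=f|U_Q$ and $\theta(Qz)^{2k}$ have weight $k$ on $\Gamma_1(N)\cap\Gamma_0(Q)$, with the same character. This character is $(\frac Q\cdot)$ if $k\notin\Z$, by \cite[Propositions 1.3 and 1.5]{Sh}, and it is trivial if $k\in\Z$. It follows that $G/\theta^{2k}$, and hence also
$$\Phi=G\psi,$$
is invariant under $\Gamma_1(N)\cap\Gamma^0(Q)$. Here $\Gamma^0(Q)$ is the group of matrices whose upper right entry is divisible by $Q$. Thus $\Phi\in\Rc(M,T)$. Moreover, for $\sigma\in\Gamma_1(N)$ the function $\Phi\circ\sigma$ depends only on the top row of $\sigma$, viewed as a point of $\Pj^1(\F_p)\times\Pj^1(\F_{p'})$.

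For each point $(x,y)$ of this product, choose $\sigma_{x,y}\in\Gamma(N_0T)$ with top row $(x,y)$, and set
$$F_{x,y}=\overline{\Phi\circ\sigma_{x,y}}\in\overline\Rc.$$
Given $\gamma\in\Gamma_0(T)$, let $x_\gamma$ and $y_\gamma$ be the points with $x_\gamma\gamma=(0:1)$ and $y_\gamma\gamma=(0:1)$. By \eqref{group}, the four quantities $x_\gamma$, $y_\gamma$, $\gamma\bmod N_0$ and $a(\gamma)\bmod T$ are uniform and independent.

\begin{lemma}\label{entries}
{\rm(a)} We have $W^{Ct}F_{x,y}\in\Ac$ for all $x,y$.

{\rm(b)} If $(x,y)\ne(x_\gamma,y_\gamma)$, then $F_{x,y}^\gamma=O(q^{-CR^2})$. For some $\kappa\in\F^\times$ depending on $\gamma$,
$$F^\gamma_{x_\gamma,y_\gamma}=\kappa\,\psi_\gamma\,f_\gamma(Q^2z)+O(q^{-CR^2}).$$

{\rm(c)} Suppose also that $\gamma\in\Gamma_1(N)$. There are $\xi_x,\zeta_y\in\F^\times$, depending on $\gamma$, such that for $x\ne x_\gamma$ and $y\neq y_\gamma$,
$$F_{x,y}^\gamma=\overline\psi\sum_n\overline a_{Qn}\,\xi_x^n\zeta_y^n\,q^{n/Q}.$$
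\end{lemma}

\begin{proof}
Put $\sigma=\sigma_{x,y}\gamma=\mat abcd$. Then $\sigma\equiv\gamma\pmod N$, and $F_{x,y}^\gamma$ is the reduction of $(G|\sigma)(\psi|\sigma)$. By Lemma~\ref{prelim}(b),
\begin{equation}\label{sum}
F_{x,y}^\gamma=\psi_\gamma\sum_{i=0}^{Q-1}\kappa_if_{\gamma_i}(\beta_iz),
\end{equation}
where $\kappa_i\in\F^\times$ and $\alpha_i\sigma=\gamma_i\beta_i$. Taking $\gamma=1$, we deduce (a) from Lemma~\ref{prelim}(c) and \eqref{psi}.

The substitution $\beta_i$ multiplies exponents by $A_i^2/Q^2$, where
$$A_i=\gcd(a+iQc,\,Q^2c)=\gcd(a+iQc,\,Q^2).$$
Note that $p\mid a$ exactly when $x=x_\gamma$, and $p'\mid a$ exactly when $y=y_\gamma$. If $(x,y)\ne(x_\gamma,y_\gamma)$, then each $A_i$ is prime to $p$ or to $p'$, so $A_i^2/Q^2\le16$. This gives the first part of (b).

If $(x,y)=(x_\gamma,y_\gamma)$, then $Q\mid a$, the entry $c$ is prime to $Q$, and $A_i=Q\gcd(a/Q+ic,Q)$. Exactly one $i$ has $A_i=Q^2$, and all others have $A_i^2/Q^2\le4R^2$. For that one $i$ we may take $\beta_i=\diag(Q^2,1)$. Since $Q\equiv1\pmod N$, we then have $\gamma_i\equiv\mat1i01\gamma\pmod N$, so $f_{\gamma_i}$ is a non-zero multiple of $f_\gamma$. Now \eqref{sum} gives the second part of (b).

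In (c) we have $\sigma\in\Gamma_1(N)$. Its top row is $(1:m)$ for an integer $m$, where $m\bmod p$ is determined by $x$ and $\gamma$, and $m\bmod p'$ by $y$ and $\gamma$. Hence $\Phi\circ\sigma=\Phi(z+m)=\psi(z)G(z+m)$. By the Chinese remainder theorem, $e(m/Q)$ is a $p$-th root of unity determined by $m\bmod p$, times a $p'$-th root of unity determined by $m\bmod p'$.
\end{proof}

By hypothesis there is a $\gamma_0$ such that $f_{\gamma_0}$ contains a term $q^{-\nu}$ with $\nu>0$. We fix $\nu$ and the coset $\Gamma_1(N)\gamma_0$, and choose the representative $\gamma_0$ in $\Gamma_0(T)$. Put $a_*=a(\gamma_0)$, define $\rho$ by
$$\rho\,a_*^2\equiv-\nu Q^2\pmod t,$$
and let $\pi$ be the corresponding map from Lemma~\ref{sections}. We study the $(p+1)\times(p'+1)$ matrix over $\Lc$ given by
$$P=(P_{x,y}),\qquad P_{x,y}=\pi F_{x,y}.$$
By Lemmas~\ref{sections}(a) and \ref{entries}(b), every entry of $P^\gamma$ other than the one at $(x_\gamma,y_\gamma)$ is $O(q^{-CR^2})$. We call the remaining entry \emph{special}.

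\begin{lemma}\label{minor}
Every non-zero $r\times r$ minor $D$ of $P$ satisfies
$$\E\max(\ord D^\gamma,0)\ll rR^2.$$
\end{lemma}

\begin{proof}
Lemmas~\ref{sections}(b) and \ref{entries}(a) give $\E\ord D^\gamma\ll rR^2$. So it suffices to prove the same bound for $\E\max(-\ord D^\gamma,0)$.

Only finitely many negative exponents $-\nu'$ occur in the series $f_\gamma$, as $\gamma$ varies. Call $\gamma$ \emph{exceptional} if $\rho\,a(\gamma)^2\equiv-\nu'Q^2\pmod t$ for one of them. This condition says that $\nu\,a(\gamma)^2\equiv\nu'a_*^2\pmod t$, so by \eqref{fibres} it has probability $\ll1/R$.

The special entry is always $O(q^{-CR^4})$. If $\gamma$ is not exceptional, it is $O(q^{-CR^2})$. Indeed, by \eqref{psi} the factor $\psi_\gamma$ does not change classes modulo $t$, and no polar term of $f_\gamma(Q^2z)$ lies in the class selected by $\pi$.

Independently of $a(\gamma)$, the special entry lies in our minor with probability at most $r^2/R^2$. Each term of the determinant contains it at most once. Since $r\ll R$, we conclude that
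$$\E\max(-\ord D^\gamma,0)\ll rR^2+\frac1R\cdot\frac{r^2}{R^2}\cdot R^4\ll rR^2.\qedhere$$
\end{proof}

\begin{lemma}\label{rank}
The matrix $P$ has rank $\gg R$.
\end{lemma}

\begin{proof}
Consider those $\gamma$ for which
\begin{equation}\label{good}
\gamma\equiv\gamma_0\pmod{N_0},\qquad a(\gamma)\equiv a_*\pmod T.
\end{equation}
They have probability $\gg1/R$, and they lie in $\Gamma_1(N)\gamma_0$. For such $\gamma$ the term $q^{-\nu Q^2}$ of $f_\gamma(Q^2z)$ is in the selected class. Since $R$ is large, Lemma~\ref{entries}(b) and \eqref{psi} give
\begin{equation}\label{bigpole}
\ord P^\gamma_{x_\gamma,y_\gamma}\le-\nu Q^2.
\end{equation}
In particular the rank $r$ of $P$ is positive. We may suppose that $r\le R/2$.

Let $D$ be a non-zero $r\times r$ minor, with rows $I$ and columns $J$. Given \eqref{good}, we have $x_\gamma\notin I$ and $y_\gamma\notin J$ with probability at least $1/4$. For such $\gamma$, the minor of $P^\gamma$ with rows $I\cup\{x_\gamma\}$ and columns $J\cup\{y_\gamma\}$ is zero, because it has size $r+1$. Expanding it expresses $D^\gamma P^\gamma_{x_\gamma,y_\gamma}$ as a signed sum of products of $r+1$ entries, none of them special. By \eqref{bigpole},
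$$\ord D^\gamma\ge\nu Q^2-C(r+1)R^2\gg R^4.$$
This holds with probability $\gg1/R$. So Lemma~\ref{minor} gives $R^3\ll rR^2$.
\end{proof}

By Lemma~\ref{rank} we may fix a non-zero $r\times r$ minor $D$ of $P$, with rows $I$ and columns $J$, such that $R\ll r\le R/2$. Let $Y=C_1R^2$, where $C_1\ge1$ is a constant to be chosen. Let $\mathcal U$ be the set of classes $a\bmod T$ with $a\equiv1\pmod{\ell^h}$, so that $|\mathcal U|\gg R$. For $a\in\mathcal U$ put
$$K(a)=\#\{0\le n\le QY:\ n\equiv\rho a^2Q\pmod t,\ \ \overline a_{Qn}\ne0\}.$$
Since $R$ is large, $a_{Qn}=0$ for all $n<0$.

Suppose that $\gamma\in\Gamma_1(N)$, $x_\gamma\notin I$ and $y_\gamma\notin J$. This has probability $\gg1$, and given it, $a=a(\gamma)$ is uniform in $\mathcal U$. By Lemmas~\ref{sections}(a) and \ref{entries}(c),
$$\big(P^\gamma_{x,y}\big)_{x\in I,\,y\in J}=\overline\psi\,(V+V'),\qquad V=\sum_n\overline a_{Qn}q^{n/Q}\,\big(\xi_x^n\zeta_y^n\big)_{x\in I,\,y\in J},$$
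where the sum is over the $n$ counted by $K(a)$, and the entries of $V'$ are $O(q^Y)$. The matrix $V$ is a sum of $K(a)$ matrices of rank one, and its entries have order at least $0$.

Expand $\det(V+V')$ by linearity in the rows. Any term using more than $K(a)$ rows of $V$ vanishes, and so
$$\ord D^\gamma\ge(r-K(a))Y-Crt.$$
If $K(a)\le r/2$, the right side is at least $rY/4$ for large $R$. If this happened for half of the $a\in\mathcal U$, we would get $\E\max(\ord D^\gamma,0)\gg C_1rR^2$, with an implied constant independent of $C_1$. For $C_1$ large enough this contradicts Lemma~\ref{minor}. Fix such a $C_1$.

Then $K(a)>r/2$ for $\gg R$ values of $a$. By \eqref{fibres} these give $\gg R$ distinct classes $\rho a^2Q$ modulo $t$. Hence there are $\gg rR\gg R^2$ integers $0\le n\le QY\le4C_1R^4$ with $\overline a_{Qn}\ne0$. Discarding $n=0$ proves Theorem~\ref{pair}, with $C_0=4C_1$. \qed

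\section{Optimality and limits of the method}\label{opt}

\noindent The form $\eta(24z)=\sum_{n\in\Z}(-1)^nq^{(6n+1)^2}$ shows that the last assertion of Theorem~\ref{main} is sharp. Consequently the term $t^2$ in Lemma~\ref{sections}(b) cannot be replaced by $o(t^2)$. The same form shows that the hypothesis of a pole cannot simply be dropped from Theorem~\ref{pair}. Its coefficient of index $pp'n$ vanishes unless $n$ is $pp'$ times a square, and this leaves only $O(R)$ values of $n\le C_0R^4$.

The exponent $2/3$ comes from a balance of two costs. Suppose we take $t=R^\tau$ in place of $t\asymp R$. A minor has size $O(R)$, so it detects at most $O(R)$ coefficients in each class modulo $t$. For each row of the minor, the supersingular points cost $t^2$ and the poles at the cusps cost $R^3/t$. Summing over the pairs of primes, the argument can detect about $R^3t$ coefficients up to $X=R^4(t^2+R^3/t)$. The resulting exponent is $(3+\tau)/(7-\tau)$ for $\tau\le1$ and $(3+\tau)/(4+2\tau)$ for $\tau\ge1$. It is largest at $\tau=1$.

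This calculation describes the present argument only. It remains open whether a form with a pole mod $\lambda$ must have $\gg X$, or even $X^{1-o(1)}$, non-zero coefficients up to $X$.

\end{document}
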